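\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lat}{\mathcal{L}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lcm}{lcm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{intro}{Theorem}

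\title[Irrational zeta values in sumsets and short intervals]{Irrational zeta values in sumsets and in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the location of the odd weights $k$ for which $\zeta(k)$ is irrational. We prove that the sum of any two subsets of $[s,2s]$ of positive density comes within $O(\log s)$ of such a weight. This follows from a linear independence theorem which holds for the non-critical values of every Dirichlet $L$-function. We also show that almost all intervals near $s$ of length much larger than $s^{1/3}$ contain such a weight. In particular, at least $cs^{2/3}$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$ are irrational, for an absolute constant $c>0$.
\end{abstract}

\maketitle

\noindent
{\small 2020 \textit{Mathematics Subject Classification.}\\
Primary 11J72, 11M06.\\
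Secondary 11B13, 11G55, 11H06.}

\tableofcontents

\section*{Introduction}

The values of Dirichlet $L$-functions at integers $k\ge2$ are among the simplest periods of hyperplane arrangements. Brown \cite{Bro09} expressed the periods of the braid arrangement through multiple zeta values. Tosi \cite{Tos} did the same for the arrangement of the full monomial group, where multiple polylogarithms at roots of unity take their place. A stated motivation of \cite{Bro16,Tos} is the question of which of these periods are irrational, and above all which odd zeta values.

After Ap\'ery's theorem on $\zeta(3)$ \cite{Ape}, Ball and Rivoal \cite{BR} proved that infinitely many odd zeta values are irrational, and Fauzan \cite{Fau} has recently settled the case of $\zeta(5)$. The lower bound for the number of irrational values up to $\zeta(s)$ was improved in \cite{FSZ}, and then brought to the order $\sqrt{s/\log s}$ by Lai and Yu \cite{LY}. Fischler \cite{Fis21} reached the same order for the dimension of their span. Fischler, Lai, Sprang and Zudilin \cite{FLSZ} have now obtained the order $\sqrt{s\log\log s/\log s}$ for the count. For Dirichlet $L$-functions, bounds of order $\sqrt{s/\log s}$ are due to Mistiaen \cite{Mis} and to Kumar and Tosi \cite{KT}, under restrictions on the character.

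Less is known about where the irrational values are. Zudilin \cite{Zud} showed that one of $\zeta(\ell+2),\zeta(\ell+4),\dots,\zeta(8\ell-1)$ is irrational for every odd $\ell$. Fischler \cite{Fis17} found linearly independent values with widely spaced weights, and Davidson \cite{Dav} has treated several explicit windows. We know of no published result that places an irrational value in an interval $[s,s+o(s)]$.

The purpose of this paper is to find irrational values in prescribed sets of weights, which may be made of very short pieces. Throughout, $[a,b]$ denotes an interval of integers. For a Dirichlet character $\chi$, we call $L(k,\chi)$ \emph{non-critical} if $k\ge2$ and $\chi(-1)=(-1)^{k+1}$. For the character modulo $1$ these are the odd zeta values.

\begin{intro}[see Theorem~\ref{theo: sumsets}]\label{intro: sumsets}
There is an absolute constant $c>0$ with the following property. Let $\chi$ be a Dirichlet character modulo $q$, let $s\ge2$ and $1\le T\le s$, and let $\A,\B\subseteq[s,2s]$. Then $\Q(\chi)$ and the non-critical values $L(k,\chi)$ with $k\in\A+\B+[0,T-1]$ span a $\Q$-vector space of dimension at least
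\[
c\,\sqrt{\frac{T\,\#\A\,\#\B}{q\,s^2\log s}}.
\]
\end{intro}

\noindent
Suppose for instance that $\A$ and $\B$ have at least $\delta s$ elements each. Then some odd $k$ with $\zeta(k)$ irrational lies within $O(\delta^{-2}\log s)$ of $\A+\B$. No structure is required of the two sets.

Our second result concerns single intervals.

\begin{intro}[see Theorem~\ref{theo: almost all} and Corollary~\ref{cor: count}]\label{intro: almost all}
Let $\varepsilon>0$, $s\ge 2$ and $1\le T\le s^{1/2-\varepsilon}$. For all but $O_\varepsilon(s^2/T^3)$ integers $a\in[s,2s]$, the interval $[a,a+T]$ contains an odd $k$ such that $\zeta(k)$ is irrational.

Consequently, there is an absolute constant $c>0$ such that, for every odd $s\ge3$, at least $c\,s^{2/3}$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$ are irrational.
\end{intro}

\noindent
The same bound on the exceptional set holds for every Dirichlet $L$-function, with an extra factor $\log s$ and a constant depending on $q$. Moreover, there are no exceptions once $T$ is a large multiple of $\sqrt{s\log s}$ (Proposition~\ref{prop: intervals}).

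Let us explain the method. We work with kernels
\[
W(x,t)=\sum_{k\in\K}\frac{Q_k(x)}{(t-x)^k},
\]
where the $Q_k$ are polynomials and $\K$ is an essentially arbitrary set of pole orders. We sum $\sgn(t)\chi(t)(t-n)^iW(x,t)$ over the integers $|t|>X$ and expand at a point $x=n\in q\Z$. The first $T$ Taylor coefficients are linear forms in $L$-values whose weights lie in $\K-i+[0,T-1]$, and this is how sumsets arise. A priori the denominators of these forms are of size $e^{O(sX)}$. They drop to $s^{O(D)}$, where $D$ bounds the degrees of the $Q_k$, if $W(x,t)$ is a polynomial in $x$ for every integer $|t|\le X$. The pigeonhole principle gives kernels with this property for which the linear forms are small.

The main difficulty is to show that the forms do not all vanish, since $T$ may be tiny compared with the number of unknown polynomials. This is where the exponent $i$ is used. Each new value of $i$ supplies new linear forms and imposes no new condition on the poles of $W$. We prove a zero estimate which counts all these forms, for an arbitrary set of exponents. For Theorem~\ref{intro: almost all} we also sum over the progressions $t\equiv n \pmod a$. If the relevant zeta values are rational, each dyadic range of $a$ forces many successive minima of the lattice of kernels to be large. We then add up these contributions and compare the total with the covolume.

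Several ingredients come from earlier work. The use of Siegel's lemma for odd zeta values, with denominators that grow only like a power of the weight, is due to Fischler \cite{Fis21}, and our construction is closest to his. The zero estimate is a difference analogue of Shidlovsky's lemma at several points \cite{BB,Fis18}. The rescaled values $a^{-k}\zeta(k)$ play a role related to that of the twists in \cite{FSZ,LY}. Lemma~\ref{lemma: upper rank} is an interpolation determinant argument in the sense of Laurent \cite{Lau}. The geometry of arrangements is not needed in the proofs.

\medskip

We mention what remains open. We do not prove that a positive proportion of the odd zeta values are irrational, and we obtain no new individual value. We do not know whether the factor $\log s$ can be removed from Theorem~\ref{intro: sumsets}. Some thickening of the sumset is necessary, because $\A+\B$ may consist of even numbers. It would also be interesting to obtain kernels with prescribed $\K$ from explicit period integrals, as this might lead to a cheaper proof of non-vanishing.

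\medskip

The paper has two parts. The first introduces the kernels, estimates the resulting linear forms and proves the zero estimate. The second contains the proofs of Theorems~\ref{intro: sumsets} and~\ref{intro: almost all}, followed by further consequences for Dirichlet $L$-functions.

\section{Regular kernels and a zero estimate}

In the first section we attach linear forms in $L$-values to a kernel. In the second we bound their denominators and coefficients when the kernel is regular. The third section shows that a non-zero regular kernel cannot make too many of these forms vanish.

The main parameter is a positive integer $X$, which tends to infinity while the data $\K,J,T,q$ and the periodic functions introduced below stay fixed. Implied constants may depend on these data, but not on $X$ or on the kernel. We set $\sgn(0)=0$.

\subsection{Kernels and their tails}

For a periodic function $f\colon\Z\to\C$ and an integer $k\ge2$, put
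\[
Z(k,f)=\sum_{u\in\Z\setminus\{0\}}\frac{\sgn(u)f(u)}{u^k}.
\]

\begin{example}\label{example: characters}
For a Dirichlet character $\chi$ we have $Z(k,\chi)=(1-(-1)^k\chi(-1))L(k,\chi)$. This equals $2L(k,\chi)$ in the non-critical case and $0$ otherwise. If $f(u)=\mu^u$ for a root of unity $\mu$, then $Z(k,f)=\mathrm{Li}_k(\mu)-(-1)^k\mathrm{Li}_k(\mu^{-1})$.
\end{example}

\noindent
Fix a non-empty finite set $\K$ of positive integers and write
\[
N=\#\K,\qquad S=\max\K,\qquad \nu(\kappa)=\#(\K\cap[1,\kappa]).
\]
Fix also integers $J$ and $T$ with $1\le J\le\min\K-2$ and $1\le T\le S$.

\begin{definition}
A \emph{kernel} is a rational function
\[
W(x,t)=\sum_{k\in\K}\frac{Q_k(x)}{(t-x)^k},\qquad Q_k\in\Q[x].
\]
It is \emph{$X$-regular} if $W(x,t)\in\Q[x]$ for every integer $t$ with $|t|\le X$.

We denote by $U(D)$ the lattice of kernels for which all $Q_k$ are integer-valued of degree less than $D$. It has the basis $\binom{x}{e}(t-x)^{-k}$ with $0\le e<D$ and $k\in\K$, and $\|W\|$ is the maximum norm of the coordinates of $W$ in this basis. The sublattice of $X$-regular kernels is denoted by $U(D,X)$.
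\end{definition}

\begin{definition}
Let $W$ be a kernel, $\varphi$ a periodic function, $i\in[0,J]$ and $n\in[-X,X]$. The corresponding \emph{tail} is
\[
F_{\varphi,i,n}(x)=\sum_{|t|>X}\sgn(t)\varphi(t)(t-n)^iW(x,t),
\]
where $t$ runs over the integers.
\end{definition}

\noindent
Since $i\le\min\K-2$, the series converges to a holomorphic function on $|x|<X+1$. Note that
\begin{equation}\label{eq: recentering}
F_{\varphi,i,n}=\sum_{b=0}^i\binom ib(-n)^{i-b}F_{\varphi,b,0}.
\end{equation}

\begin{lemma}\label{lemma: expansion}
Write $\varphi_n(u)=\varphi(n+u)$. For $|y|<1$ we have
\begin{align*}
F_{\varphi,i,n}(n+y)={}&\sum_{k\in\K}Q_k(n+y)\sum_{m\ge0}\binom{k+m-1}{m}Z(k+m-i,\varphi_n)\,y^m\\
&-\sum_{\substack{|t|\le X\\ t\ne n}}\sgn(t-n)\varphi(t)(t-n)^iW(n+y,t).
\end{align*}
\end{lemma}

\begin{proof}
For $|t|>X$ we have $\sgn(t)=\sgn(t-n)$. Complete the sum to all $t\ne n$, set $u=t-n$, and expand $(u-y)^{-k}$ in powers of $y$.
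\end{proof}

\noindent
We will need the pole orders not to be concentrated near the bottom of $\K$.

\begin{definition}
The set $\K$ is \emph{balanced} if $\nu(\kappa)/\kappa\le N/S$ for all $\kappa\in\K$.
\end{definition}

\begin{lemma}\label{lemma: balanced}
Every non-empty set $\K_0\subseteq[s,3s]$ has a balanced subset with at least $\#\K_0/3$ elements.
\end{lemma}

\begin{proof}
Choose $S\in\K_0$ maximizing $\#(\K_0\cap[1,S])/S$ and take $\K=\K_0\cap[1,S]$. Then $\#\K\ge S\,\#\K_0/(3s)\ge\#\K_0/3$.
\end{proof}

\subsection{Denominators and sizes}

We write $Q[x_0,\dots,x_m]$ for the divided difference of order $m$ of a polynomial $Q$. Repeated nodes are allowed, and $t^{(k)}$ stands for the node $t$ repeated $k$ times. Let $D$ be an integer with $2X\le D=O(X)$, and set
\[
\Lambda=\gcd\left(D!,\ \lcm(1,\dots,D)^{2S}\right),\qquad H=(4+\log S)D.
\]
The next lemma is a variant of classical estimates for binomial polynomials.

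\begin{lemma}\label{lemma: divided differences}
Let $Q$ be an integer-valued polynomial of degree less than $D$. For all $m\le2S$ and all integers $x_0,\dots,x_m$ we have $\Lambda\,Q[x_0,\dots,x_m]\in\Z$. Moreover, for every fixed $\gamma$ and all large $X$,
\begin{equation}\label{eq: H}
X^\gamma\,2^{X+D}\Lambda\le e^H.
\end{equation}
\end{lemma}

\begin{proof}
The polynomial $Q$ is an integer combination of the $\binom{x-x_0}{e}$ with $e<D$, and for $e\ge1$
\[
\frac1{x-x_0}\binom{x-x_0}{e}=\frac1e\binom{x-x_0-1}{e-1}.
\]
Hence $\lcm(1,\dots,D)\,Q[x_0,x]$ is an integer-valued polynomial in $x$. By induction, $\lcm(1,\dots,D)^m$ is a denominator for $Q[x_0,\dots,x_m]$. So is $D!$, because $D!\,Q\in\Z[x]$. This proves the first claim.

By the prime number theorem,
\[
\log\Lambda\le\sum_{p\le D/S}2S\log D+\sum_{D/S<p\le D}\frac{D\log p}{p-1}=(2+\log S+o(1))D.
\]
Since $2^{X+D}\le2^{3D/2}<e^{1.1D}$, the inequality \eqref{eq: H} follows.
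\end{proof}

\begin{lemma}\label{lemma: sizes}
Let $\varphi$ be a fixed periodic function. The following statements hold for all large $X$.
\begin{enumerate}
\item The sublattice $U(D,X)$ of $U(D)$ is cut out by $S(2X+1)$ linear forms with integer coefficients. For each of them, the absolute values of the coefficients add up to at most $e^H/4$.
\item For $W\in U(D)$ and $b\in[0,J]$ we have
\[
F_{\varphi,b,0}(x)=\sum_{m\ge0}c_{\varphi,b,m}(W)\left(\frac{2x}{X}\right)^m,\qquad|c_{\varphi,b,m}(W)|\le\frac{e^H}{4}\|W\|.
\]
\item Let $W\in U(D,X)$, $i\in[0,J]$, $|n|\le X$ and $j<T$. The coefficient of $y^j$ in $\Lambda F_{\varphi,i,n}(n+y)$ is an integer combination of the values of $\varphi$ and of the numbers $Z(k+m-i,\varphi_n)$ with $k\in\K$ and $0\le m<T$. The absolute values of these integers add up to at most $X^{-1}e^H\|W\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|x|\le X+1$ and $e<D$ we have $\left|\binom xe\right|\le\binom{X+e}{e}\le2^{X+D}$, so $|Q_k(x)|\le D2^{X+D}\|W\|$. By Cauchy's formula on the circle $|x|=X+1$, every divided difference of $Q_k$ with nodes in $[-X,X]$ is at most $(X+1)D2^{X+D}\|W\|$ in absolute value.

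For $1\le r\le S$, the coefficient of $(x-t)^{-r}$ in the Laurent expansion of $W(x,t)$ at $x=t$ is
\[
\sum_{k\in\K,\ k\ge r}(-1)^kQ_k[t^{(k-r+1)}].
\]
Multiplying these expressions by $\Lambda$ gives the forms in (1), by Lemma~\ref{lemma: divided differences}.

For $|x|\le X/2$ and $|t|>X$ we have $|t-x|\ge|t|/2$. Thus $F_{\varphi,b,0}(x)=O(D2^{X+D}\|W\|)$ on this disc, and (2) follows from Cauchy's inequalities and \eqref{eq: H}.

If $W$ is $X$-regular and $|t|\le X$, then $W(x,t)$ equals its polynomial part $\sum_k(-1)^kQ_k[t^{(k)},x]$. The coefficient of $y^j$ in $W(n+y,t)$ is therefore
\[
\sum_{k\in\K}(-1)^kQ_k[t^{(k)},n^{(j+1)}].
\]
These divided differences have order $k+j\le2S$. The Taylor coefficients of $Q_k$ at $n$ are divided differences too. Now (3) follows from Lemmas~\ref{lemma: expansion} and~\ref{lemma: divided differences}.
\end{proof}

\subsection{The zero estimate}

Later we will replace the $L$-values in Lemma~\ref{lemma: expansion} by rational numbers over which we have no control. For this reason, the zero estimate allows arbitrary power series in their place.

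Let $I\subseteq[0,J]$ be non-empty, and let $\F$ be an $r$-dimensional $\Q$-vector space of $q$-periodic functions $\Z\to\Q$. For every $n\in\Z$ let $\Phi_n$ be a linearly independent subset of $\F$, possibly empty, with $\Phi_{n+q}=\Phi_n$. Put
\[
\alpha=\frac1q\sum_{n=1}^q\#\Phi_n.
\]

\begin{definition}
An $X$-regular kernel $W$ is \emph{degenerate} if there are power series $z_{n,\varphi,i,k}\in\Q[[y]]$, depending on $n$ only modulo $q$, such that
\begin{equation}\label{eq: degenerate}
\sum_{k\in\K}Q_k(n+y)\,z_{n,\varphi,i,k}(y)\equiv\sum_{|t|\le X}\sgn(t-n)\varphi(t)(t-n)^iW(n+y,t)\pmod{y^T}
\end{equation}
for all integers $|n|\le X/4$, all $\varphi\in\Phi_n$ and all $i\in I$.
\end{definition}

\begin{proposition}\label{prop: zero estimate}
Let $W\neq0$ be a degenerate kernel with $\deg Q_k<D$ for all $k$, and let $\kappa$ be the largest $k$ with $Q_k\ne0$. Then
\[
\bigl(\nu(\kappa)+(J+1)r\bigr)D\ \ge\ 2\kappa X+\frac{\alpha T\,\#I}{2}X-O(1),
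\]
where the implied constant depends only on $\K$, $J$, $T$ and $q$.
\end{proposition}

\begin{proof}
We build a determinant from the translates of $W$, show that it is non-zero, and compare its degree with the number of its zeros. Note that $r\le q$. We may assume that $X$ is large in terms of $\K$, $J$ and $q$.

\smallskip\noindent\emph{The determinant.}
Let $P_1,\dots,P_\rho$ be a basis of the $\Q$-span of the $Q_k$, so that $\rho\le\nu(\kappa)$. We can write
\[
W(x,t)=\sum_{e=1}^\rho P_e(x)E_e(t-x),
\]
where each $E_e(u)$ is a rational combination of the $u^{-k}$ with $k\in\K$ and $k\le\kappa$. After renumbering, $E_1$ has a pole of order exactly $\kappa$. For $m\ge0$ set
\[
W_m(x,t)=W(x+mq,t+mq)=\sum_{e}P_e(x+mq)E_e(t-x).
\]
Let $\ell=\rho+(J+1)r$ and $Y=X-\ell q$. Define $\sigma_X(t)$ to be $\sgn(t)$ for $|t|>X$ and $0$ otherwise, and define $\sigma_Y$ likewise. The function
\[
\tau_m(t)=\sigma_Y(t)-\sigma_X(t+mq)
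\]
has finite support in $\Z$. For $\varphi\in\F$ and $b\in[0,J]$, consider the rational function
\[
B^{(m)}_{\varphi,b}(x)=\sum_{t\in\Z}\tau_m(t)\varphi(t)(t-x)^bW_m(x,t).
\]
Let $v_m\in\Q(x)^\ell$ be the column vector whose entries are the $P_e(x+mq)$, followed by the $B^{(m)}_{\varphi,b}(x)$ with $\varphi$ in a fixed basis of $\F$ and $b\in[0,J]$. Put
\[
\Delta(x)=\det(v_0,\dots,v_{\ell-1}).
\]
For $m<\ell$, the function $\tau_m$ vanishes wherever $|t+mq|>X$. Since $W$ is $X$-regular and $J<\min\K$, all entries of $v_m$ are then polynomials of degree less than $D$. So $\Delta$ is a polynomial of degree at most $\ell D$.

\smallskip\noindent\emph{Non-vanishing.}
Let $\psi(t)=\sigma_Y(t+q)-\sigma_Y(t)$, so that $\tau_m(t+q)=\tau_{m+1}(t)+\psi(t)$. The function $\psi$ has finite support, and its sum over any residue class modulo $q$ telescopes to $2$. Let $G(x)$ be the matrix with entries
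\[
G_{(\varphi,b),e}(x)=\sum_{t\in\Z}\psi(t)\varphi(t)(t-x)^bE_e(t-x).
\]
Replacing $(x,t)$ by $(x+q,t+q)$ in the definition of $B^{(m)}_{\varphi,b}$ gives
\begin{equation}\label{eq: recursion}
v_{m+1}(x)=\begin{pmatrix}1&0\\-G(x)&1\end{pmatrix}v_m(x+q)\qquad(m\ge0).
\end{equation}

Suppose that $\Delta=0$. Then some $v_j$ with $j<\ell$ lies in the $\Q(x)$-span of $v_0,\dots,v_{j-1}$. By \eqref{eq: recursion}, this span contains every $v_m$. Hence the $\Q(x)$-vector space $\mathcal N$ of row vectors $(g,\beta)$ that annihilate all the $v_m$ is non-zero. Here $g$ has $\rho$ entries and $\beta$ has $(J+1)r$ entries. Again by \eqref{eq: recursion}, the space $\mathcal N$ is stable under
\[
(g,\beta)\longmapsto(g-\beta G,\ \beta)(x-q).
\]
If $(g,0)\in\mathcal N$, then $\sum_eg_e(x)P_e(x+mq)$ vanishes identically as a polynomial in $m$. As the $P_e$ are linearly independent, this forces $g=0$. So $\mathcal N$ projects isomorphically onto a non-zero space of vectors $\beta$ which is stable under $x\mapsto x-q$. The reduced echelon basis of that space is unique, so it is invariant under this translation and therefore constant.

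Take $(g,\beta)\in\mathcal N$ with $\beta$ constant and non-zero. Since $\beta$ determines $g$, we get $g(x)=(g-\beta G)(x-q)$. In the first coordinate this reads
\begin{equation}\label{eq: coboundary}
g_1(x)-g_1(x+q)=\sum_{t\in\Z}\psi(t)\,\beta_t(t-x)\,E_1(t-x),\qquad\beta_t(u)=\sum_{\varphi,b}\beta_{\varphi,b}\,\varphi(t)\,u^b.
\end{equation}
The polynomial $\beta_t$ depends only on $t$ modulo $q$, and it is non-zero for some $t=t_0$. Its degree is at most $J<\kappa$. Thus $\beta_{t_0}(u)E_1(u)$ has a pole at $u=0$, with leading term $a\,u^{-j}$, say, where $a\ne0$ and $j\ge1$.

For each $t\equiv t_0\pmod q$, take the coefficient of $(t-x)^{-j}$ in the Laurent expansion of \eqref{eq: coboundary} at $x=t$, and add up these coefficients. The left-hand side gives $0$ by telescoping, whereas the right-hand side gives $2a$. This contradiction shows that $\Delta\ne0$.

\smallskip\noindent\emph{The zeros.}
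Let $n$ be an integer with $|n|\le Y$. We work in the ring of power series in $y=x-n$. For every $m<\ell$ the function $W_m(x,n)$ is a polynomial, so
\begin{equation}\label{eq: polar relation}
\sum_ey^\kappa E_e(-y)\,P_e(x+mq)\equiv0\pmod{y^\kappa}.
\end{equation}
The coefficients $y^\kappa E_e(-y)$ are polynomials independent of $m$, and the first one is a unit. An invertible operation on the first row therefore shows that $\operatorname{ord}_n\Delta\ge\kappa$.

Suppose moreover that $|n|\le X/4-\ell q$. Let $\varphi\in\Phi_n$, $i\in I$ and $m<\ell$. We apply \eqref{eq: degenerate} at the point $n+mq$ and replace $t$ by $t+mq$, which yields
\[
\sum_kQ_k(x+mq)\,z_{n,\varphi,i,k}(y)\equiv\sum_{t\in\Z}\bigl(\sgn(t-n)-\sigma_X(t+mq)\bigr)\varphi(t)(t-n)^iW_m(x,t)
\]
modulo $y^T$. The first factor in the sum over $t$ equals $\bigl(\sgn(t-n)-\sigma_Y(t)\bigr)+\tau_m(t)$. The function $\sgn(t-n)-\sigma_Y(t)$ has finite support, vanishes at $t=n$ and does not depend on $m$. Using $t-n=(t-x)+y$, we obtain
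\begin{equation}\label{eq: row relation}
\sum_{b=0}^i\binom ib y^{i-b}B^{(m)}_{\varphi,b}(x)\equiv\sum_e\gamma_e(y)P_e(x+mq)\pmod{y^T}
\end{equation}
with power series $\gamma_e$ that are independent of $m$.

Changing the basis of $\F$ multiplies $\Delta$ by a non-zero constant, so we may assume that the basis contains $\Phi_n$. Then \eqref{eq: row relation} gives a unipotent row operation which makes the $\#\Phi_n\,\#I$ rows indexed by $\Phi_n\times I$ divisible by $y^T$. It leaves the first $\rho$ rows unchanged, so we can still apply \eqref{eq: polar relation} afterwards. Hence $\operatorname{ord}_n\Delta\ge\kappa+T\,\#I\,\#\Phi_n$.

Summing over $n$, we conclude that
\[
\ell D\ge\kappa(2Y+1)+T\,\#I\sum_{|n|\le X/4-\ell q}\#\Phi_n=2\kappa X+\frac{\alpha T\,\#I}{2}X-O(1).\qedhere
\]
\end{proof}

\noindent
For $0<\eta\le1$ we set
\[
D_\eta=\left\lceil(1+\eta)(2X+1)\frac SN\right\rceil.
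\]
Then $D_\eta\ge2X$, and by Lemma~\ref{lemma: sizes}(1) the lattice $U(D_\eta,X)$ has rank at least $2\eta SX$.

\begin{corollary}\label{cor: zero estimate}
Assume that $\K$ is balanced and that
\[
4\eta S+8(J+1)r\,\frac SN<\alpha T\,\#I.
\]
If $X$ is large in terms of $\K,J,T,q$ and $\eta$, then $U(D_\eta,X)$ contains no non-zero degenerate kernel.
\end{corollary}

\begin{proof}
Since $\K$ is balanced, $\nu(\kappa)D_\eta\le2\kappa X+2\eta SX+O(1)$ for every $\kappa\in\K$. Also $D_\eta\le4SX/N+O(1)$. For large $X$ these bounds contradict Proposition~\ref{prop: zero estimate}.
\end{proof}

\section{Irrational values in sumsets and short intervals}

We now combine the estimates of the first part. In Section~2.1 we construct kernels with small tails and derive a general lower bound for the dimension of a span of $L$-values. Theorem~\ref{intro: sumsets} is deduced in Section~2.2. Section~2.3 is devoted to Theorem~\ref{intro: almost all}, and Section~2.4 to short intervals for general $L$-functions.

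\subsection{Kernels with small tails}

We keep the notation $\K,N,S,J,T$, and we fix a non-empty set $I\subseteq[0,J]$.

\begin{proposition}\label{prop: dimension}
Assume that $\K$ is balanced, and let $f\colon\Z\to\C$ be a non-zero $q$-periodic function. Let $V$ be the $\Q$-span of the values of $f$ and of the numbers $Z(k+m-i,f)$ with $k\in\K$, $0\le m<T$ and $i\in I$. Then $d=\dim V$ satisfies
\[
d^2\ge\frac{\eta^2N}{3072\,J\,(4+\log S)},\qquad\text{where}\quad\eta=\min\left(1,\frac{T\,\#I}{8qS}\right).
\]
\end{proposition}

\begin{proof}
Suppose on the contrary that
\begin{equation}\label{eq: contrary}
\eta^2N>3072\,Jd^2(4+\log S).
\end{equation}
Let $X$ be large, take $D=D_\eta$, and put
\[
h=\frac{2H}{\eta},\qquad\omega=2dh,\qquad\Omega=\omega+h+H\le4dh,\qquad M=\lceil3\Omega\rceil.
\]

\smallskip\noindent\emph{Construction of the kernel.}
Consider the kernels in $U(D)$ with all coordinates between $0$ and $e^h$. The logarithm of their number is at least
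\[
hND\ge(1+\eta)(2X+1)Sh=(2X+1)S(h+H)+(2X+1)SH.
\]
On these kernels, each of the $S(2X+1)$ forms of Lemma~\ref{lemma: sizes}(1) takes at most $e^{h+H}$ values. By Lemma~\ref{lemma: sizes}(2), each coefficient $c_{f,b,m}$ lies in one of at most $e^{2\Omega}$ squares of side $e^{-\omega}$.

We sort the kernels into classes according to the values of the forms and to the squares containing $c_{f,b,m}$ for $b\in[0,J]$ and $m<M$. The logarithm of the number of classes is at most $(2X+1)S(h+H)+2(J+1)M\Omega$. Since $D\le3(2X+1)S/N$, the assumption \eqref{eq: contrary} gives
\[
2(J+1)M\Omega\le16J\Omega^2\le\frac{1024\,Jd^2H^2}{\eta^2}<(2X+1)SH.
\]
Hence two of the kernels lie in the same class. Their difference is a non-zero $W\in U(D,X)$ with $\|W\|\le e^h$ and $|c_{f,b,m}(W)|\le\sqrt2\,e^{-\omega}$ for $m<M$.

As $(2/3)^M\le e^{-\Omega}$, it follows that $|F_{f,b,0}(x)|\le5e^{-\omega}$ for $|x|\le X/3$. By \eqref{eq: recentering} and Cauchy's inequalities, for $|n|\le X/4$ all Taylor coefficients of $F_{f,i,n}$ at $n$ are bounded by $5(1+X)^Je^{-\omega}$.

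\smallskip\noindent\emph{A linear functional.}
Fix a basis $\theta_1,\dots,\theta_d$ of $V$, independent of $X$, such that $\theta_1$ is a non-zero value of $f$. Let $\delta$ be a common denominator for the coordinates of the given generators of $V$. Let $\Xi$ be the set of coefficients of $y^j$ in $\delta\Lambda F_{f,i,n}(n+y)$, for $j<T$, $i\in I$ and $n\in q\Z$ with $|n|\le X/4$. By Lemma~\ref{lemma: sizes}(3) and \eqref{eq: H}, every $\xi\in\Xi$ lies in $V$, has integer coordinates bounded by $e^{h+H}$, and satisfies $|\xi|\le e^{H-\omega}$.

We claim that $\theta_1$ is not in the $\Q$-span of $\Xi$. Otherwise, Cramer's rule expresses a non-zero integer multiple of $\theta_1$ as a combination of at most $d$ elements of $\Xi$, with coefficients bounded by $(d-1)!\,e^{(d-1)(h+H)}$. Since $H\le h/2$, this gives
\[
|\theta_1|\le d!\,e^{(d-1)(h+H)+H-\omega}\le d!\,e^{-h},
\]
which is false for large $X$. Therefore there is a $\Q$-linear map $\lambda\colon V\to\Q$ which vanishes on $\Xi$ and has $\lambda(\theta_1)=1$.

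\smallskip\noindent\emph{Conclusion.}
The function $\varphi=\lambda\circ f$ is non-zero. Let $\F=\Q\varphi$, and let $\Phi_n$ be $\{\varphi\}$ if $q\mid n$ and empty otherwise. Thus $r=1$ and $\alpha=1/q$. Applying $\lambda$ to the first $T$ Taylor coefficients in Lemma~\ref{lemma: expansion} shows that $W$ is degenerate, with
\[
z_{n,\varphi,i,k}(y)=\sum_{m<T}\binom{k+m-1}{m}\lambda\bigl(Z(k+m-i,f)\bigr)y^m.
\]
On the other hand, \eqref{eq: contrary} implies $2(J+1)/N<\eta$, so
\[
4\eta S+8(J+1)\frac SN<8\eta S\le\alpha T\,\#I.
\]
This contradicts Corollary~\ref{cor: zero estimate}, whose threshold for $X$ does not depend on $\lambda$.
\end{proof}

\subsection{Sumsets}

Let $f$ be a non-zero $q$-periodic function. For a finite set $\mathcal E$ of integers $\ge2$, we denote by $d_f(\mathcal E)$ the dimension of the $\Q$-span of the values of $f$ and of the numbers $Z(k,f)$ with $k\in\mathcal E$. In particular $d_f(\mathcal E)\ge1$. From now on, $c$ and $C$ stand for positive absolute constants, which may change from line to line.

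We first treat the sum of a long set and a short one.

\begin{proposition}\label{prop: long and short}
Let $s\ge2$ and $J,T\in[1,s]$. For all non-empty sets $\A\subseteq[s,2s]$ and $\B\subseteq[0,J]$ we have
\[
d_f\bigl(\A+\B+[0,T-1]\bigr)\ \ge\ c\,\min\left(1,\frac{T\,\#\B}{qs}\right)\sqrt{\frac{\#\A}{J\log s}}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma: balanced}, the set $\A+J\subseteq[s,3s]$ has a balanced subset $\K$ with $N\ge\#\A/3$. We have $\min\K\ge J+2$ and $T\le s\le S\le3s$. Take $I=J-\B$. Then $\K-I\subseteq\A+\B$, and Proposition~\ref{prop: dimension} gives the claim.
\end{proof}

\begin{theorem}\label{theo: sumsets}
Let $s\ge2$ and $T\in[1,s]$. For all $\A,\B\subseteq[s,2s]$ we have
\[
d_f\bigl(\A+\B+[0,T-1]\bigr)\ \ge\ c\,\sqrt{\frac{T\,\#\A\,\#\B}{q\,s^2\log s}}.
\]
\end{theorem}

\begin{proof}
If $\A$ is empty or $T\,\#\B<qs$, the right-hand side is at most $1$ for small $c$. Otherwise, put
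\[
J=\left\lceil\frac{qs^2}{T\,\#\B}\right\rceil\le\min\left(s,\frac{3qs^2}{T\,\#\B}\right).
\]
We can cover $[s,2s]$ by at most $2s/J$ intervals $[b_0,b_0+J]$ with $b_0\in[s,2s]$. For one of them, the set $\B'=(\B-b_0)\cap[0,J]$ satisfies
\[
\#\B'\ge\frac{J\,\#\B}{2s}\ge\frac{qs}{2T}.
\]
Let $s'=s+b_0\le3s$ and $\A'=\A+b_0\subseteq[s',2s']$. Then $\A'+\B'\subseteq\A+\B$ and $T\,\#\B'/(qs')\ge1/6$. Proposition~\ref{prop: long and short}, applied to $\A'$, $\B'$ and $s'$, gives the lower bound $c\sqrt{\#\A/(J\log s)}$. The upper bound on $J$ finishes the proof.
\end{proof}

\noindent
The values of a Dirichlet character $\chi$ span $\Q(\chi)$. By Example~\ref{example: characters}, Theorem~\ref{intro: sumsets} is the case $f=\chi$.

\begin{example}
Let $s\ge2$ and $m\le s$, and prescribe $L\le m$ consecutive residue classes modulo $m$, starting from $a_0$. If $L\ge C(m^2\log s)^{1/3}$, then one of these classes contains an odd $k\in[2s,5s]$ with $\zeta(k)$ irrational.

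Indeed, take $T=\lfloor L/3\rfloor$. Let $\A$ and $\B$ consist of the elements of $[s,2s]$ whose residues lie in $a_0+[0,T-1]$ and $[0,T-1]$ respectively. Both sets have at least $sT/(2m)$ elements, so the bound of Theorem~\ref{theo: sumsets} for $f=1$ exceeds $1$. In particular, any fixed proportion of consecutive classes can be prescribed once $m$ is a large enough multiple of $\log s$.
\end{example}

\subsection{Almost all short intervals}

Taking for $\B$ an interval in Proposition~\ref{prop: long and short} proves Theorem~\ref{intro: almost all} up to a factor $\log s$. To remove this factor we use many periodic functions at once.

In this section $J=T$ and $I=[0,T]$. We assume that $\K$ is balanced and that
\begin{equation}\label{eq: rationality}
\zeta(k)\in\Q\quad\text{for all odd }k\in\K+[-T,T-1].
\end{equation}
We take $D=D_1$, which is at most $5SX/N$ for large $X$, and we let $\Lambda$ and $H$ refer to this value of $D$. Write $\Lat=U(D,X)$.

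Let $\varphi_{a,n}$ be the indicator function of $n+a\Z$. For an integer $A\ge1$, let $\Theta_A$ be the linear map which sends $W\in\Lat\otimes\Q$ to the family of coefficients of $y^j$ in $F_{\varphi_{a,n},i,n}(n+y)$, where
\[
1\le a\le A,\qquad|n|\le X/4,\qquad0\le i\le T,\qquad0\le j<T.
\]
The translate of $\varphi_{a,n}$ by $n$ is $\varphi_{a,0}$, and $Z(k,\varphi_{a,0})=a^{-k}Z(k,1)$. By \eqref{eq: rationality} and Lemma~\ref{lemma: sizes}(3), there is a positive integer $\delta$, independent of $X$, such that $\delta\Lambda\Theta_A$ takes integer values on $\Lat$.

We show that $\Theta_A$ has large rank on $\Lat$, but small rank on the short vectors of $\Lat$.

\begin{lemma}\label{lemma: lower rank}
Suppose that $AT^2\le8S$ and $16AS<TN$. For large $X$, the rank of $\Theta_A$ is at least $AT^2X/4$.
\end{lemma}

\begin{proof}
Let $q=\lcm(1,\dots,A)$ and let $\F$ be the span of all $\varphi_{a,n}$ with $a\le A$, so that $r\le A^2$. The set $\Phi_n=\{\varphi_{1,n},\dots,\varphi_{A,n}\}$ is linearly independent, as one sees by evaluating at $n+1,\dots,n+A$. Thus $\alpha=A$. By Lemma~\ref{lemma: expansion}, every $W$ with $\Theta_A(W)=0$ is degenerate.

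For $\eta=AT^2/(8S)\le1$ we have
\[
4\eta S+8(T+1)r\,\frac SN<\frac{AT^2}{2}+\frac{AT(T+1)}{2}\le\alpha T\,\#I.
\]
By Corollary~\ref{cor: zero estimate}, the map $\Theta_A$ is injective on the sublattice $U(D_\eta,X)$ of $\Lat$. This sublattice has rank at least $2\eta SX=AT^2X/4$.
\end{proof}

\begin{lemma}\label{lemma: upper rank}
Let $A$ be fixed, $X$ large and $h\ge H$. On the span of the vectors $W\in\Lat$ with $\|W\|\le e^h$, the rank of $\Theta_A$ is at most $80\,TA^2h$.
\end{lemma}

\begin{proof}
Let $\rho$ be this rank, which we may assume to be positive. Note that $\rho\le ND=O(X)$. There are $\rho$ vectors of $\Lat$ of norm at most $e^h$ and $\rho$ coordinates of $\Theta_A$ which form a non-zero determinant $\mathcal D$. By integrality and \eqref{eq: H},
\[
\log|\mathcal D|\ge-\rho\log(\delta\Lambda)\ge-\rho H.
\]

There are at most $R=2TA^2$ pairs $(\varphi,b)$, where $\varphi$ is the indicator function of a residue class of modulus at most $A$ and $b\in[0,T]$. For $|n|\le X/4$, the Taylor coefficients of $(2x/X)^m$ at $n$ are bounded by $(2/3)^m$. So, by \eqref{eq: recentering}, each coordinate of $\Theta_A$ is a series in the functionals $c_{\varphi,b,m}$ whose coefficients are bounded by $(1+X)^T(2/3)^m$. On the chosen vectors, these functionals are bounded by $e^{h+H}$.

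We expand $\mathcal D$ by the Cauchy--Binet formula, which applies by absolute convergence. This gives
\[
|\mathcal D|\le\rho!^2\left((1+X)^Te^{h+H}\right)^\rho\sum\left(\frac23\right)^{m_1+\dots+m_\rho},
\]
where the sum runs over all sets of $\rho$ distinct triples $(\varphi_l,b_l,m_l)$. Each value of $m$ occurs at most $R$ times in such a set, so $m_1+\dots+m_\rho\ge\rho^2/(2R)-\rho$. Using this for half of the exponent, we see that the sum is at most
\[
\left(\frac23\right)^{\rho^2/(4R)-\rho/2}\prod_{m\ge0}\left(1+\left(\frac23\right)^{m/2}\right)^R.
\]
The product converges, and $\log(3/2)>2/5$. Therefore
\[
\log|\mathcal D|\le\rho\bigl(h+H+O(\log X)\bigr)-\frac{\rho^2}{10R}.
\]
Comparing the two bounds for $\mathcal D$, we find $\rho\le10R\bigl(h+2H+O(\log X)\bigr)\le40Rh$.
\end{proof}

\begin{proposition}\label{prop: minima}
Assume \eqref{eq: rationality}, and let $w$ be the number of integers $A\in\{1,2,4,8,\dots\}$ with
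\begin{equation}\label{eq: range of A}
A\le\min\left(\frac{8S}{T^2},\ \frac{TN}{3200\,S\,(4+\log S)}\right).
\end{equation}
Then $wNT^3\le C\,S^2\log S$.
\end{proposition}

\begin{proof}
Let $1\le\lambda_1\le\dots\le\lambda_g$ be the successive minima of $\Lat$ with respect to $\|\cdot\|$, where $g=O(X)$ is the rank of $\Lat$.

The lattice of integer solutions of a system of linearly independent integral equations has covolume at most the product of the Euclidean norms of the equations. By Lemma~\ref{lemma: sizes}(1), the covolume of $\Lat$ is thus at most $e^{S(2X+1)H}$. Minkowski's second theorem \cite[Chapter VIII]{Cas} bounds $\lambda_1\cdots\lambda_g$ by $g^{g/2}$ times the covolume. Hence, for large $X$,
\begin{equation}\label{eq: Minkowski}
\sum_{l=1}^g\log\lambda_l\le3SXH\le\frac{15\,S^2(4+\log S)}{N}X^2.
\end{equation}

Now let $A$ be a power of $2$ satisfying \eqref{eq: range of A}, and put $h_A=TX/(640A)$. Then $h_A\ge H$, and the assumptions of Lemma~\ref{lemma: lower rank} hold. By Lemmas~\ref{lemma: lower rank} and~\ref{lemma: upper rank}, the vectors of norm at most $e^{h_A}$ span a subspace of $\Lat\otimes\Q$ of codimension at least
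\[
\frac{AT^2X}{4}-80\,TA^2h_A=\frac{AT^2X}{8}.
\]
So at least $AT^2X/8$ of the numbers $\log\lambda_l$ exceed $h_A$. The real intervals $(h_A/2,h_A]$ are pairwise disjoint, whence
\[
\sum_{l=1}^g\log\lambda_l=\int_0^\infty\#\{l\mid\log\lambda_l>h\}\,dh\ \ge\ \sum_A\frac{h_A}{2}\cdot\frac{AT^2X}{8}=\frac{wT^3}{10240}X^2.
\]
Together with \eqref{eq: Minkowski}, this proves the claim.
\end{proof}

\begin{theorem}\label{theo: almost all}
For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ with the following property. Let $s\ge2$ and $1\le T\le s^{1/2-\varepsilon}$. Then there are at most $C(\varepsilon)s^2/T^3$ integers $a\in[s,2s]$ such that $\zeta(k)$ is rational for all odd $k\in[a,a+T]$.
\end{theorem}

\begin{proof}
The statement is trivial for $T=1$ and for bounded $s$. After replacing $T$ by $\lfloor T/2\rfloor$, it suffices to prove the bound for the set $\A$ of those $a\in[s,2s]$ such that $\zeta(k)$ is rational for all odd $k\in[a,a+2T]$.

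Suppose that $\A$ is non-empty. By Lemma~\ref{lemma: balanced}, there is a balanced set $\K\subseteq\A+T$ with $N\ge\#\A/3$. It satisfies \eqref{eq: rationality}, $\min\K\ge T+2$ and $s\le S\le3s$. If $N\le s^2/T^3$, we are done. Otherwise the right-hand side of \eqref{eq: range of A} is at least
\[
\frac{s^{2\varepsilon}}{9600\,(4+\log3s)},
\]
so $w\ge\varepsilon\log s$ for large $s$. Proposition~\ref{prop: minima} then gives $N\le C\varepsilon^{-1}s^2/T^3$.
\end{proof}

\begin{corollary}\label{cor: count}
For every odd $s\ge3$, at least $c\,s^{2/3}$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(s)$ are irrational.
\end{corollary}

\begin{proof}
By Ap\'ery's theorem we may assume that $s$ is large. Apply Theorem~\ref{theo: almost all} to $s'=\lfloor s/3\rfloor$, with $\varepsilon=1/10$ and $T=\lceil(2C(\varepsilon)s')^{1/3}\rceil$. For at least $s'/2$ integers $a\in[s',2s']$, the interval $[a,a+T]$ contains an odd $k\le s$ with $\zeta(k)$ irrational. Each such $k$ arises from at most $T+1$ values of $a$.
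\end{proof}

\subsection{Short intervals for Dirichlet $L$-functions}

We conclude with the consequences of Proposition~\ref{prop: long and short} for intervals. They apply to every non-zero $q$-periodic function $f$, and they allow any finite-dimensional space in place of $\Q$.

\begin{proposition}\label{prop: intervals}
Let $V\subseteq\C$ be a $\Q$-vector space of dimension $d$ containing the values of $f$. For $2\le T\le s$, let $E(s,T)$ be the number of $a\in[s,2s]$ such that $Z(k,f)\in V$ for all $k\in[a,a+T]$. Then
\[
E(s,T)\le C\,d^2\left(\frac{q^2s^2}{T^3}+\frac{qs}{T}\right)\log s.
\]
Moreover, for all $2\le T\le s$,
\[
d_f\bigl([s,s+T]\bigr)\ge\frac{c\,T}{\sqrt{qs\log s}}.
\]
\end{proposition}

\begin{proof}
Let $\A$ be the set counted by $E(s,T)$, which we may assume to be non-empty. Put $T'=\lfloor T/2\rfloor$, $J=\min(T',\lceil qs/T'\rceil)$ and $\B=[0,J]$. Then $d_f(\A+\B+[0,T'-1])\le d$ and $T'J\le2qs$. Proposition~\ref{prop: long and short} gives
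\[
E(s,T)\le C\,d^2\,\frac{q^2s^2}{T^2J}\log s.
\]
The two possible values of $J$ lead to the two terms of the first claim.

For the second claim we may assume that $T\ge4$ and $T^2\ge qs$, since it is trivial otherwise. Let $V$ be the space whose dimension is $d=d_f([s,s+T])$. Then $E(s,T')\ge T'$, and the first claim yields $T\le Cd^2qs\log s/T$.
\end{proof}

\noindent
Let $\chi$ be a Dirichlet character, and take $f=\chi$ and $V=\Q(\chi)$. For a suitable constant $C_\chi$ and all large $s$, the interval $[s,s+C_\chi\sqrt{s\log s}]$ contains a weight $k$ for which $L(k,\chi)$ is non-critical and does not lie in $\Q(\chi)$. Almost all intervals near $s$ of length much larger than $(s\log s)^{1/3}$ contain such a weight. As in Corollary~\ref{cor: count}, the number of these weights up to $s$ is at least $c_\chi s^{2/3}/(\log s)^{1/3}$ for large $s$. This applies for example to the even values $\beta(2),\beta(4),\dots$ of Dirichlet's beta function.

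\end{document}
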